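\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\field}{\mathbf{k}}
\newcommand{\faceof}{\prec}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\vpdim}{vpdim}
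\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}

\title{Virtual Resolutions of Arbitrary Modules on Simplicial Toric Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We show that every finitely generated graded module over the Cox ring of an $n$-dimensional simplicial toric variety, projective or not, has a submodule of projective dimension at most $n$ that defines the same sheaf. In the projective case we show that a virtual resolution of length $n$ is needed exactly when the sheaf has a closed associated point.
\end{abstract}
\maketitle

\section{Introduction}

Hilbert's syzygy theorem bounds the length of a minimal free resolution by the number of variables. For the Cox ring $S$ of a toric variety $X$, this number exceeds $\dim X$ by the rank of the class group, which can be arbitrarily large. Berkesch, Erman, and Smith~\cite{BES} proposed to recover a bound in terms of $\dim X$ by resolving only the sheaf that a module defines.

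\begin{definition*}[{\cite[Definition~1.1]{BES}}]
  A \emph{virtual resolution} of a graded $S$-module $M$ is a complex $F_0\leftarrow F_1\leftarrow\cdots$ of graded free $S$-modules whose sheafification is a resolution of $\widetilde{M}$. The least length of such a complex is denoted $\vpdim M$.
\end{definition*}

They proved that $\vpdim M\leq\dim X$ on products of projective spaces, and asked about other toric varieties. Yang stated their question as follows. Here $B$ is the irrelevant ideal.

\begin{conjecture}[{\cite[Conjecture~1.1]{Yang}}]
  \label{conj:syzygy}
  If $X$ is a smooth toric variety of dimension $n$ and $I$ is a $B$-saturated ideal, then $\vpdim S/I\leq n$.
\end{conjecture}

The main theorem of Yang's paper settles the monomial case on complete varieties, by means of a free resolution of a different module.

\begin{theorem*}[\cite{Yang}]
  If $X$ is complete and simplicial of dimension $n$, and $I$ is a non-irrelevant $B$-saturated monomial ideal, then $I=J:B^{\infty}$ for some monomial ideal $J$ with $\pdim S/J\leq n$.
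\end{theorem*}

Hanlon, Hicks, and Lazarev then proved the conjecture for projective varieties, and Brown and Erman gave a second proof which covers the simplicial case. See also \cite{FH,FS}.

\begin{theorem*}[{\cite[Corollary~C]{HHL}, \cite{BE}}]
  If $X$ is projective and simplicial of dimension $n$, then $\vpdim M\leq n$ for every finitely generated graded $S$-module $M$.
\end{theorem*}

Both proofs resolve the diagonal. Short resolutions of the diagonal exist without projectivity \cite{HHL,Yang26}, but the passage from the diagonal to a module uses a vanishing theorem for an ample line bundle. The resulting complexes also need not be acyclic: Cranton Heller~\cite{CH} gives an example in which homology persists under all multiples of the twist. It is suggested in \cite{HHL} that projectivity might be weakened, and Brown and Erman ask whether $\widetilde{M}$ always comes from a module of projective dimension at most $n$. Our main theorem answers both questions.

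\begin{theorem}
  \label{thm:main}
  Let $X$ be any simplicial toric variety of dimension $n$, and let $M$ be a finitely generated graded $S$-module. Then $M$ has a graded submodule $M'$ such that $M/M'$ is $B$-torsion and $\pdim M'\leq n$.
\end{theorem}

The variety need not be projective or even complete, so Conjecture~\ref{conj:syzygy} holds in full. Theorem~\ref{thm:general} gives the optimal bound for non-simplicial fans as well.

The bound $n$ is attained by the structure sheaf of a point. In the projective case we show that points are the only reason for it to be attained.

\begin{theorem}
  \label{thm:shorter}
  Let $X$ be a projective simplicial toric variety of dimension $n\geq1$, and let $M$ be a finitely generated graded $S$-module. If $\widetilde{M}$ has a closed associated point, then $\vpdim M=n$. Otherwise there is a finitely generated graded module $M'$ with $\widetilde{M'}\cong\widetilde{M}$ and $\pdim M'\leq n-1$.
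\end{theorem}

In particular every curve in $X$ without embedded points has a virtual resolution of length equal to its codimension, that is, it is virtually Cohen--Macaulay. Berkesch, Klein, Loper, and Yang~\cite{BKLY} proved this for curves defined by squarefree monomial ideals in products of projective spaces, and asked about more general toric varieties.

Saving one step for an ideal $I$ gives a short virtual resolution of $S/I$ with a single generator, as in Yang's theorem.

\begin{theorem}
  \label{thm:ideals}
  Let $X$ be a projective simplicial toric variety of dimension $n\geq 1$, and let $I$ be any $B$-saturated homogeneous ideal.
  \begin{enumerate}
  \item The module $S/I$ has a virtual resolution of length at most $n$ with $F_0=S$.
  \item If $X$ is a surface, a product of projective spaces, or smooth of Picard rank $2$, then $I=J:B^{\infty}$ for some homogeneous ideal $J$ with $\pdim S/J\leq n$.
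  \end{enumerate}
\end{theorem}

For products of projective spaces, part (2) extends \cite[Theorem~5.1]{BES} from points to arbitrary subschemes.

The proof of Theorem~\ref{thm:main} does not construct $M'$ in one step. A submodule that is maximal among those of projective dimension at most $n$ will do, provided that every module that is not $B$-torsion has \emph{some} nonzero submodule of projective dimension at most $n$. This can be checked on one torus orbit at a time, and there we are free to borrow an ample line bundle from a different compactification of the torus. For Theorems~\ref{thm:shorter} and~\ref{thm:ideals} we use a cell complex of dimension $n+1$, and then remove two steps by a depth argument.

Two questions remain open. First, we do not know whether the conclusion of Theorem~\ref{thm:ideals}(2) holds for non-monomial ideals on every complete simplicial toric variety. In that generality we obtain a submodule of $S/I$ of projective dimension at most $n$, but only the bound $n+1$ for a module of the form $S/J$ (Corollary~\ref{cor:ideals}). Second, we do not know whether Theorem~\ref{thm:shorter} needs projectivity.

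\section{Acknowledgments}

Several of the tools below come from earlier work. The periodic cell complexes of Section~\ref{sec:cellular} go back to Bayer and Sturmfels~\cite{BS}, Bayer, Popescu, and Sturmfels~\cite{BPS}, and Bondal~\cite{Bondal}. The differential we use is that of the resolution of the diagonal in~\cite{HHL}; see also~\cite{BCSY}. Lemma~\ref{lem:truncation} is a version of Cranton Heller's computation for ceiling truncations~\cite{CH}. Section~\ref{sec:shorter} was suggested by the theorem that the conic modules of a toric ring have an endomorphism ring of global dimension equal to the Krull dimension~\cite{SVdB,FMS}. Lemma~\ref{lem:hull} adapts the hulls of finite projective dimension of Auslander and Buchweitz~\cite{AB}. We prove the versions that we need.

\section{Notations and Conventions}

We work over a field $\field$. The variety $X=X(\Sigma)$ is a normal toric variety of dimension $n$. As usual for Cox rings, we assume that the rays $v_1,\ldots,v_N$ of $\Sigma$ span the ambient space. We identify a cone $\sigma$ with the set of indices of its rays. The Cox ring is $S=\field[x_1,\ldots,x_N]$, and $B$ is generated by the monomials $x_{\widehat{\sigma}}=\prod_{i\notin\sigma}x_i$ for $\sigma\in\Sigma$. The minimal primes of $B$ are generated by variables and have height at least $2$.

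The character lattice of $X$ embeds in $\bbZ^N$ by $m\mapsto(\langle m,v_i\rangle)_i$. We call its image $\Lambda_X$, so that $S$ is graded by $\Cl(X)=\bbZ^N/\Lambda_X$. A module is \emph{$B$-torsion} if each element is killed by a power of $B$. Such a module defines the zero sheaf. We refer to \cite{CLS} for standard facts about toric varieties.

By $\pdim M$ we mean the least length of a resolution of $M$ by finitely generated graded \emph{free} modules. If $X$ is complete, then the grading is positive and this is the usual projective dimension. By the horseshoe lemma, the condition $\pdim\leq p$ is preserved by extensions.

Inequalities, floors, and ceilings of vectors in $\bbR^N$ are taken coordinatewise. For cells $c,c'$ we write $c'\faceof c$ when $c'$ is a face of $c$.

\section{Cellular Resolutions}
\label{sec:cellular}

In this section $\Lambda\subset\bbZ^N$ is any subgroup, and $S$ is graded by $\bbZ^N/\Lambda$. Fix a finite set of linear forms $\Lambda\to\bbZ$ that includes the $N$ coordinates. The hyperplanes on which these forms take integer values cut $\Lambda_{\bbR}$ into relatively open polytopes, which are the cells of a complex $\Delta$. The group $\Lambda$ acts freely on the cells, with finitely many orbits. We orient the cells invariantly, with all vertices positive, and write $\mathcal{E}(c,c')\in\{0,\pm1\}$ for the incidence numbers.

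The floor and ceiling of each of our forms are constant on a cell $c$. In particular we have vectors $\fl{c},\ce{c}\in\bbZ^N$, and if $c'\faceof c$ then
\[\fl{c}\leq\fl{c'}\leq\ce{c'}\leq\ce{c}.\]
For $a,b\in\bbZ^N$ define the subcomplexes
\[\Delta_a=\{m\in\Lambda_{\bbR}\mid m\leq a\},\qquad \Delta_{b,a}=\{m\in\Lambda_{\bbR}\mid b\leq m\leq a\}.\]
We call $\Delta_{b,a}$ a \emph{box}. A box is compact and convex, and $\Delta_a$ is an increasing union of boxes.

Our cells are labeled by vector spaces in place of monomials.

\begin{definition}
  Let $M$ be a graded $S$-module. A \emph{labeling} of $\Delta$ by $M$ is a collection of subspaces $W_c\subset M_{\fl{c}}$ such that $W_{c+\lambda}=W_c$ for $\lambda\in\Lambda$, and $x^{\fl{c'}-\fl{c}}W_c\subset W_{c'}$ for $c'\faceof c$.
\end{definition}

A labeling gives free modules
\[C(W)_i=\bigoplus_{c\in\Delta/\Lambda,\ \dim c=i}S\otimes_{\field}W_c,\]
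where $1\otimes w$ has degree $\deg w+\deg x^{\ce{c}-\fl{c}}$ for $w\in W_c$. They come with maps
\[\partial(1\otimes w)=\sum_{c'\faceof c}\mathcal{E}(c,c')\,x^{\ce{c}-\ce{c'}}\otimes x^{\fl{c'}-\fl{c}}w,\]
where the term for $c'$ lies in the summand of the orbit of $c'$. The \emph{augmentation} $C(W)_0\to M$ sends $1\otimes w$ to $x^{\ce{c}-\fl{c}}w$. None of these formulas depends on the representative $c$.

\begin{lemma}
  \label{lem:strands}
  For $a\in\bbZ^N$, the degree $a$ part of $C(W)$ is the cellular chain complex
  \[\cdots\to\bigoplus_{c\subset\Delta_a,\ \dim c=1}W_c\to\bigoplus_{c\subset\Delta_a,\ \dim c=0}W_c,\]
  whose maps have components $\mathcal{E}(c,c')x^{\fl{c'}-\fl{c}}$. The augmentation sends $w\in W_c$ to $x^{a-\fl{c}}w$. In particular $C(W)$ is a complex of length at most $\rank\Lambda$, and the augmentation is a chain map.
\end{lemma}
\begin{proof}
  In degree $a$, the summand of the orbit of $c$ is the sum of the spaces $x^u\otimes W_c$ with $u\geq0$ and $u+\ce{c}\in a+\Lambda$. Each such $u$ equals $a-\ce{c+\lambda}$ for a unique $\lambda\in\Lambda$, and $u\geq0$ says that $c+\lambda\subset\Delta_a$. With these representatives, $\partial$ sends $x^{a-\ce{c}}\otimes w$ to $\sum\mathcal{E}(c,c')x^{a-\ce{c'}}\otimes x^{\fl{c'}-\fl{c}}w$.
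\end{proof}

The largest labeling is $W_c=M_{\fl{c}}$. We write $\Phi(M)$ for the corresponding complex. The functor $\Phi$ is exact, and the augmentation $\Phi(M)\to M$ is natural. If $M$ has a finer grading, by $\bbZ^N/\Lambda'$ with $\Lambda'\subset\Lambda$, then the formula for the degree of $1\otimes w$ gives $\Phi(M)$ that grading too.

\begin{example}
  Let $\Lambda=\bbZ\cdot(1,-1)$, as for $X=\bbP^1$, and use only the coordinate forms. There is one orbit of vertices and one orbit of edges, and $\Phi(M)$ is the complex
  \[S(-1)\otimes M_{-1}\xrightarrow{\ x_2\otimes x_1-x_1\otimes x_2\ }S\otimes M_0.\]
\end{example}

We can compute $\Phi$ on a free module of rank one. We write such a module as $x^gS$ for a Laurent monomial $x^g$.

\begin{lemma}
  \label{lem:truncation}
  The augmentation makes $\Phi(x^gS)$ a resolution of the submodule
  \[\tau(x^gS)=\operatorname{span}_{\field}\{x^h\mid\Delta_{g,h}\neq\emptyset\}\subset x^gS.\]
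\end{lemma}
\begin{proof}
  A basis element of $\Phi(x^gS)$ consists of an orbit of cells and a tensor $x^u\otimes x^v$, where $u\geq0$, $v\geq g$, and $v\in\fl{c}+\Lambda$. Choose the unique representative $c$ with $\fl{c}=v$. The $\bbZ^N$-degree of this basis element is then $u+\ce{c}$. So the part of degree $h\in\bbZ^N$ is the cellular chain complex of the box $\Delta_{g,h}$, with each vertex mapping to $x^h$. This box is empty or contractible.
\end{proof}

\section{Short Virtual Resolutions via Maximal Submodules}
\label{sec:short}

The complex $\Phi(M)$ is usually not acyclic. To obtain an acyclic complex we use a finer cell structure and smaller labels, both taken from an auxiliary toric variety. We continue with an arbitrary subgroup $\Lambda\subset\bbZ^N$.

\begin{lemma}
  \label{lem:fan}
  There is a smooth projective toric variety $Z$ with character lattice $\Lambda$ and the following property. For every nonempty box $P$ and every maximal cone $\nu$ of $Z$, some point of $P$ maximizes all of the linear forms in $\nu$ simultaneously.
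\end{lemma}
\begin{proof}
  Each edge of a box is parallel to a line cut out in $\Lambda_{\bbR}$ by some of the equations $m_i=0$. There are finitely many such lines. Take a full-dimensional lattice zonotope having all of them among its edge directions. Let $Z$ be given by a smooth projective refinement of its normal fan \cite[Theorem~11.1.9]{CLS}. Then a vector $e$ along an edge of a box, viewed as a linear function, does not change sign on $\nu$.

  Choose $u_0$ in the interior of $\nu$ and a vertex $m_0$ of $P$ maximizing $u_0$. If $e$ is the direction of an edge leaving $m_0$, then $u_0(e)\leq0$. Since $u_0$ is interior, in fact $u_0(e)<0$, and so $u(e)\leq0$ for all $u\in\nu$. These directions generate a cone containing $P-m_0$. Hence $m_0$ maximizes every $u\in\nu$.
\end{proof}

Fix such a $Z$. Let $T=\Spec\field[\Lambda]$ be its torus, $u_\rho$ its primitive ray generators, and $D_\rho$ its invariant prime divisors. Let $\Delta$ be the cell complex defined by the coordinates together with the forms $u_\rho$. To a cell $c$ we attach the line bundle
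\[\cL_c=\cO_Z\Big(\sum_\rho\fl{u_\rho(c)}D_\rho\Big),\]
regarded as a sheaf of rational functions. Its sections on the chart of a cone $\nu$ are spanned by the characters $x^\lambda$ such that
\begin{equation}
  \label{eq:sections}
  u_\rho(\lambda+m)\geq0\quad\text{for all }\rho\in\nu\text{ and }m\in c.
\end{equation}
Thus $\cL_c\subset\cL_{c'}$ for $c'\faceof c$, and $\cL_{c+\lambda}=x^{-\lambda}\cL_c$.

\begin{lemma}
  \label{lem:bundles}
  If $P$ is a nonempty box, then $\cL_P=\sum_{c\subset P}\cL_c$ is a line bundle, and the cellular complex
  \begin{equation}
    \label{eq:bundles}
    \cdots\to\bigoplus_{c\subset P,\ \dim c=1}\cL_c\to\bigoplus_{c\subset P,\ \dim c=0}\cL_c\to\cL_P\to0
  \end{equation}
  is exact.
\end{lemma}
\begin{proof}
  Work on the chart of a maximal cone $\nu$. By \eqref{eq:sections}, the sheaf $\cL_P$ agrees there with $\cL_{c}$, where $c$ contains the point given by Lemma~\ref{lem:fan}. The part of \eqref{eq:bundles} of weight $\lambda$ is the augmented chain complex of
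  \[\{m\in P\mid u_\rho(\lambda+m)\geq0\text{ for all }\rho\in\nu\}\]
  if this set is nonempty, and is zero otherwise. The set is a convex subcomplex of $\Delta$, so its augmented chain complex is exact.
\end{proof}

It matters that $\cL_P$ is locally free, since this lets us restrict \eqref{eq:bundles} to an arbitrary subscheme.

\begin{prop}
  \label{prop:torus}
  Let $S$ be graded by $\bbZ^N/\Lambda$. Let $\mathfrak{p}\subsetneq S$ be a homogeneous ideal such that every variable is a nonzerodivisor on $S/\mathfrak{p}$. Then $S/\mathfrak{p}$ has a nonzero graded submodule of projective dimension at most $\rank\Lambda$.
\end{prop}
\begin{proof}
  Let $x=x_1\cdots x_N$ and $M=(S/\mathfrak{p})[x^{-1}]$. The degree zero part $V$ of $M$ is a nonzero quotient ring of $\field[\Lambda]$, and $M_a=x^aV$ for all $a\in\bbZ^N$. Let $Y\subset Z$ be the scheme-theoretic closure of $\Spec V\subset T$. If $\cL=\cO_Z(D)$ with $D$ invariant, then restriction to $T$ embeds $H^0(Y,\cL|_Y)$ in $V$. These embeddings are compatible with inclusions of such sheaves.

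  The $\cL_c$ fall into finitely many isomorphism classes. By Serre's theorems there is an invariant ample divisor $H$ on $Z$ such that every $\cL_c(H)|_Y$ has a nonzero section and no higher cohomology. Put
  \[V_c=H^0(Y,\cL_c(H)|_Y)\subset V,\qquad W_c=x^{\fl{c}}V_c.\]
  We have $V_c\subset V_{c'}$ for $c'\faceof c$, and $V_{c+\lambda}=x^{-\lambda}V_c$. So the $W_c$ form a labeling of $\Delta$ by $M$, consisting of nonzero finite-dimensional spaces.

  Let $P$ be a nonempty box. The complex \eqref{eq:bundles} is a bounded exact complex of vector bundles, so it stays exact after twisting by $H$ and restricting to $Y$. The terms $\cL_c(H)|_Y$ have no higher cohomology, so it also stays exact on global sections. Since $H^0(Y,\cL_P(H)|_Y)\subset V$, we conclude that
  \begin{equation}
    \label{eq:box}
    \cdots\to\bigoplus_{c\subset P,\ \dim c=1}V_c\to\bigoplus_{c\subset P,\ \dim c=0}V_c\to V
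  \end{equation}
  is exact. Direct limits are exact, so \eqref{eq:box} is also exact for $P=\Delta_a$. By Lemma~\ref{lem:strands}, that complex is isomorphic to the degree $a$ part of $C(W)\to M$, where we identify $V$ with $M_a$ by multiplication by $x^a$.

  Therefore $C(W)$ is a resolution of its image $K\subset M$ by finitely generated free modules, of length at most $\rank\Lambda$. The module $K$ is nonzero and finitely generated. For large $j$, the module $x^jK$ lies in $S/\mathfrak{p}$ and is isomorphic to a shift of $K$.
\end{proof}

We now return to the toric variety $X$ and the grading by $\Cl(X)$. Let
\[\delta=\max_{\sigma\in\Sigma}\big(|\sigma|-\dim\sigma\big),\]
which is zero exactly when $X$ is simplicial.

\begin{lemma}
  \label{lem:piece}
  A finitely generated graded module $Q$ that is not $B$-torsion has a nonzero graded submodule of projective dimension at most $n+\delta$.
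\end{lemma}
\begin{proof}
  Choose $\sigma\in\Sigma$ with $Q[x_{\widehat{\sigma}}^{-1}]\neq0$. For large $j$ the module $Q'=x_{\widehat{\sigma}}^jQ$ is nonzero, and $x_{\widehat{\sigma}}$ is a nonzerodivisor on it. Among the nonzero homogeneous elements of $Q'$, choose $y$ with maximal annihilator. Let $\alpha=\{i\mid x_iy=0\}$, so $\alpha\subset\sigma$. For $i\notin\alpha$ the elements $x_iy$ and $y$ have the same annihilator, so $x_i$ is a nonzerodivisor on $Sy$.

  Thus $Sy$ is a cyclic module over $S_\alpha=\field[x_i\mid i\notin\alpha]$ on which every variable of $S_\alpha$ is a nonzerodivisor. The lattice of relations among the degrees of these variables is
  \[\Lambda_\alpha=\{m\in\Lambda_X\mid m_i=0\text{ for }i\in\alpha\}.\]
  It has rank $n-r$, where $r$ is the dimension of the span of the $v_i$ with $i\in\alpha$. By Proposition~\ref{prop:torus}, the module $Sy$ has a nonzero graded submodule $K$ with a free resolution over $S_\alpha$ of length at most $n-r$. Tensor this resolution over $\field$ with the Koszul complex of $\field[x_i\mid i\in\alpha]$ on its variables. The result is a free resolution of $K$ over $S$ of length at most $n+|\alpha|-r$. Finally $|\alpha|-r\leq|\sigma|-\dim\sigma$, because every linear relation among the rays in $\alpha$ is one among the rays in $\sigma$.
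\end{proof}

\begin{theorem}
  \label{thm:general}
  Let $X$ be any normal toric variety of dimension $n$. Every finitely generated graded $S$-module $M$ has a graded submodule $M'$ such that $M/M'$ is $B$-torsion and $\pdim M'\leq n+\delta$. For each $X$, the bound $n+\delta$ cannot be lowered.
\end{theorem}
\begin{proof}
  Since $M$ is noetherian, we may choose $M'$ maximal among graded submodules of projective dimension at most $n+\delta$. Suppose that $M/M'$ is not $B$-torsion. By Lemma~\ref{lem:piece} it has a nonzero graded submodule $K$ with $\pdim K\leq n+\delta$. The preimage of $K$ in $M$ is an extension of $K$ by $M'$, so it also has projective dimension at most $n+\delta$. This contradicts maximality.

  For the last claim, let $\sigma$ attain the maximum in the definition of $\delta$. Let $M$ be the image of $S$ in the group algebra of $\bbZ^{N-|\sigma|}/\Lambda_\sigma$, where the variables of $\sigma$ are sent to zero. Then $M[x_{\widehat{\sigma}}^{-1}]$ is this group algebra, whose support has codimension $|\sigma|+n-\dim\sigma=n+\delta$. Any $M'$ as in the statement has the same localization, so $\pdim M'\geq n+\delta$.
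\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  This is the case $\delta=0$ of Theorem~\ref{thm:general}. Since $\widetilde{M'}=\widetilde{M}$, a free resolution of $M'$ is a virtual resolution of $M$, which proves Conjecture~\ref{conj:syzygy}.
\end{proof}

\begin{cor}
  \label{cor:ideals}
  Let $X$ be simplicial, let $I$ be a $B$-saturated homogeneous ideal, and let $k\geq0$. There are homogeneous ideals $J\subset B^kI$ and $J'\supset I$ such that
  \[J:B^\infty=I,\qquad\pdim S/J\leq n+1,\qquad J':B^\infty=S,\qquad\pdim J'/I\leq n.\]
\end{cor}
\begin{proof}
  Apply Theorem~\ref{thm:main} to $B^kI$ and to $S/I$.
\end{proof}

\begin{remark}
  The bound $n+1$ is optimal for ideals $J\subset BI$, as $X=\bbP^n$ and $I=S$ show. So the shorter resolutions of the next section cannot come from arbitrarily small submodules.
\end{remark}

\section{A Shorter Resolution}
\label{sec:shorter}

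From now on $X$ is projective and simplicial, and $n\geq1$. Let $\chi\in\Cl(X)$ be the class of a nontrivial base point free Cartier divisor. It will be ample except in the proof of Theorem~\ref{thm:ideals}(2). We apply Section~\ref{sec:cellular} to the lattice
\[\Lambda=\{m\in\bbZ^N\mid\deg x^m\in\bbZ\chi\},\]
of rank $n+1$, using only the coordinate forms.

For a $\Cl(X)$-graded module $M$ and a degree $e$, write $M_{[e]}=\bigoplus_{t\in\bbZ}M_{e+t\chi}$. This is a module over the positively graded ring $R=S_{[0]}$, whose homogeneous maximal ideal we call $R_+$. Let $\Theta$ be a set of representatives for the finitely many classes $\deg x^{\fl{c}}$ modulo $\chi$. Then $\Phi(M)$ is a complex of $\Cl(X)$-graded free modules of length at most $n+1$. Each of its terms is a finite sum of modules $S\otimes_{\field}M_{[\theta]}$ with $\theta\in\Theta$. These terms usually have infinite rank, but the homology is well behaved.

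\begin{lemma}
  \label{lem:virtual}
  If $M$ is finitely generated, then so is the homology of $\Phi(M)$. If moreover $\chi$ is ample, then $\Phi(M)\to M$ becomes a quasi-isomorphism after inverting any $x_{\widehat{\sigma}}$.
\end{lemma}
\begin{proof}
  Let $G_\bullet$ be a finite graded free resolution of $M$. By the exactness of $\Phi$ and Lemma~\ref{lem:truncation}, the complex $\Phi(M)$ is quasi-isomorphic to the subcomplex $\tau(G_\bullet)\subset G_\bullet$, compatibly with the maps to $M$. This proves the first claim.

  For the second, it suffices to show that $\tau(x^gS)$ and $x^gS$ agree after inverting $x_{\widehat{\sigma}}$, for $\sigma$ a maximal cone. Since $\sigma$ is simplicial, there is $m\in(\Lambda_X)_{\bbR}$ with $m_i=g_i$ for $i\in\sigma$. Since $\chi$ is ample, there is a monomial $x^p$ of degree $\chi$ with $p_i=0$ for $i\in\sigma$ and $p_i>0$ for $i\notin\sigma$. For large $t$, the point $m+tp\in\Lambda_{\bbR}$ satisfies $m+tp\geq g$, with equality in the coordinates of $\sigma$. So $\tau(x^gS)$ contains $x^{\ce{m+tp}}$, which is $x^g$ times a monomial in the variables outside $\sigma$.
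\end{proof}

The next statement plays the role of the Auslander--Buchsbaum formula.

\begin{prop}
  \label{prop:depth}
  Let $M$ be finitely generated and let $0\leq q\leq n+1$. Suppose that $H^j_{R_+}(M_{[\theta]})=0$ for all $j<q$ and all $\theta\in\Theta$. Then there is a quasi-isomorphism $F_\bullet\to\Phi(M)$, where $F_\bullet$ is a complex of finitely generated graded free modules in degrees $0,\ldots,n+1-q$.
\end{prop}
\begin{proof}
  The grading of $S$ is positive, and $\Phi(M)$ has finitely generated homology in nonnegative degrees. So $\Phi(M)$ has a minimal free resolution $F_\bullet$, with each $F_i$ finitely generated and $F_i=0$ for $i<0$. Let $D=\Phi(M)\otimes_S\field$. Since $\Phi(M)$ is a bounded complex of free modules, $H_i(D)\cong F_i\otimes_S\field$.

  The terms of $D$ are finite sums of the modules $M_{[\theta]}$, and its maps are given by multiplication by monomials on $M$. Hence $D$ is a complex of $R$-modules. Its homology is graded and finite-dimensional, so it is killed by a power of $R_+$. The local hypercohomology of $D$ is therefore its homology, and we have a spectral sequence
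  \[H^j_{R_+}(D_i)\Longrightarrow H_{i-j}(D).\]
  The left side vanishes unless $i\leq n+1$ and $j\geq q$. Thus $H_i(D)=0$ for $i>n+1-q$.
\end{proof}

We now show that the hypothesis with $q=2$ can be arranged whenever there are no closed associated points.

\begin{lemma}
  \label{lem:saturate}
  Let $\chi$ be ample, and let $M$ be a finitely generated module such that $\widetilde{M}$ has no closed associated point. Then there is a finitely generated module $M_1$ with $\widetilde{M_1}\cong\widetilde{M}$ such that $H^j_{R_+}((M_1)_{[\theta]})=0$ for $j=0,1$ and all $\theta\in\Theta$.
\end{lemma}
\begin{proof}
  Let $\pi\colon\Spec S\setminus V(B)\to X$ be the quotient map. Let $M_0\subset M$ be the largest graded submodule whose support outside $V(B)$ has finite image under $\pi$. The sheaf $\widetilde{M_0}\subset\widetilde{M}$ has finite support, so it is zero. Replacing $M$ by $M/M_0$, we may assume $M_0=0$. In particular $M$ has no $B$-torsion.

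  Now none of the sheaves $\mathcal{M}_e=\widetilde{M(e)}$ has a closed associated point. Indeed, such a point $z$ would give a nonzero homogeneous element of some $M[x_{\widehat{\sigma}}^{-1}]$ supported on $\pi^{-1}(z)$. Multiplying it by a large power of $x_{\widehat{\sigma}}$ gives $y\in M$ such that $x_{\widehat{\sigma}}$ is a nonzerodivisor on $Sy$. The support of $Sy$ then lies in the closure of $\pi^{-1}(z)$, so $0\neq y\in M_0$, a contradiction.

  Let $\Gamma=\bigoplus_eH^0(X,\mathcal{M}_e)$. It contains $M$, and $\Gamma/M$ is $B$-torsion. Since $\chi$ is Cartier,
  \[\Gamma_{[\theta]}=\bigoplus_{t\in\bbZ}H^0(X,\mathcal{M}_\theta\otimes\cO_X(t\chi)).\]
  This is the full module of twisted sections of a coherent sheaf on $X=\Proj R$, so its local cohomology vanishes in degrees $0$ and $1$. The summands vanish for $t\ll0$ because $\mathcal{M}_\theta$ has no closed associated point, so $\Gamma_{[\theta]}$ is finitely generated over $R$. Take $M_1$ to be the $S$-submodule of $\Gamma$ generated by $M$ and the $\Gamma_{[\theta]}$ for $\theta\in\Theta$.
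\end{proof}

These results give a virtual resolution of length at most $n-1$. The next two allow us to replace it by the free resolution of a module.

\begin{lemma}
  \label{lem:hull}
  Let $W$ be a finitely generated graded module with $\pdim W\leq q$. There is a homogeneous map $W\to Q$, injective on $H^0_B(W)$, such that $Q$ is finitely generated and $B$-torsion with $\pdim Q\leq q$.
\end{lemma}
\begin{proof}
  Let $P$ be a minimal prime of $B$ of height $b\leq q$, and put $s=q-b$. By the Artin--Rees lemma, choose $k\geq1$ with $H^0_P(W)\cap P^kW=0$. Let $A=S/\langle x_i^k\mid x_i\in P\rangle$, which is Gorenstein, and let $\overline{W}=W\otimes_SA$. Then $H^0_P(W)$ injects into $\overline{W}$.

  Write $(-)^*=\Hom_A(-,A)$. Let $L$ be a graded free resolution of $\overline{W}$ over $A$. Let $G$ be a graded free resolution of the canonical truncation of $L^*$ in cohomological degrees at most $s$, with $G^i$ finitely generated and $G^i=0$ for $i>s$. There is a spectral sequence
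  \[\Ext^j_A(\Ext^i_A(\overline{W},A),A)\Longrightarrow H_{i-j}(G^*)\qquad(0\leq i\leq s).\]
  Since $A$ is Gorenstein, the left side vanishes for $j<i$. So $G^*$ is exact in positive homological degrees. Hence $Q_P=\coker(G^*_1\to G^*_0)$ has projective dimension at most $s$ over $A$, and at most $s+b=q$ over $S$.

  Dualizing $G\to L^*$ gives a map $\overline{W}\to H_0(G^*)\subset Q_P$. Let $\mathfrak{q}\supset P$ be a prime of $S$ of height at most $q$. Then $\dim A_{\mathfrak{q}}\leq s$, so $G\to L^*$ is a quasi-isomorphism at $\mathfrak{q}$. By Gorenstein biduality, $\overline{W}\to Q_P$ is injective at $\mathfrak{q}$.

  Let $Q=\bigoplus_PQ_P$. If $H^0_B(W)\to Q$ had a nonzero kernel, then the kernel would contain an element $y$ whose annihilator is a prime $\mathfrak{q}\supset B$. As $\mathfrak{q}$ is associated to $W$, it has height at most $q$, and so it contains one of the primes $P$ above. Then $Sy\subset H^0_P(W)$ injects into $\overline{W}$, so $y$ is nonzero in $\overline{W}_{\mathfrak{q}}$. It is therefore nonzero in $Q_P$, a contradiction.
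\end{proof}

\begin{prop}
  \label{prop:acyclic}
  Let $F_\bullet$ be a complex of finitely generated graded free modules in degrees $0,\ldots,p$ such that $H_i(F)$ is $B$-torsion for $i>0$. Then there is a finitely generated graded module $M'$ with $\pdim M'\leq p$ and a surjection $M'\to H_0(F)$ with $B$-torsion kernel.
\end{prop}
\begin{proof}
  If $F_\bullet$ is acyclic, take $M'=H_0(F)$. Otherwise let $i\geq1$ be the largest index with $H_i(F)\neq0$. The module $W=\coker(F_{i+1}\to F_i)$ has projective dimension at most $p-i$, and $H_i(F)\subset H^0_B(W)$. Take $W\to Q$ as in Lemma~\ref{lem:hull}, and let $G_\bullet$ be a free resolution of $Q$ of length at most $p-i$.

  The map $W\to Q$ defines a chain map from $F_\bullet$ to $Q$ placed in degree $i$. Lift it to the corresponding shift of $G_\bullet$. Let $F'_\bullet$ be the shifted mapping cone, with $F'_j=F_j\oplus G_{j+1-i}$. This complex again lies in degrees $0,\ldots,p$. There is an exact sequence
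  \[0\to H_i(F')\to H_i(F)\to Q\to H_{i-1}(F')\to H_{i-1}(F)\to0,\]
  and the other homology modules are unchanged. Thus $H_i(F')=0$, and $H_{i-1}(F')$ surjects onto $H_{i-1}(F)$ with $B$-torsion kernel. The result follows by induction on $i$.
\end{proof}

We can now prove the remaining two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:shorter}]
  Since $X$ is simplicial, each sheaf $\widetilde{S(e)}$ is maximal Cohen--Macaulay. The depth lemma then gives
  \begin{equation}
    \label{eq:lower}
    \vpdim M\geq n-\depth\widetilde{M}_z
  \end{equation}
  for each closed point $z$ in the support of $\widetilde{M}$. If $\widetilde{M}$ has a closed associated point, then \eqref{eq:lower} and Theorem~\ref{thm:main} give $\vpdim M=n$.

  Otherwise let $\chi$ be ample and take $M_1$ as in Lemma~\ref{lem:saturate}. Proposition~\ref{prop:depth} with $q=2$ gives a free complex $F_\bullet$ in degrees $0,\ldots,n-1$ that is quasi-isomorphic to $\Phi(M_1)$. By Lemma~\ref{lem:virtual}, its higher homology is $B$-torsion and $H_0(F)$ defines the sheaf $\widetilde{M}$. Now apply Proposition~\ref{prop:acyclic}.
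\end{proof}

\begin{cor}
  If $\widetilde{M}$ is pure of dimension one on a projective simplicial toric variety of dimension $n$, then $\vpdim M=n-1$.
\end{cor}
\begin{proof}
  Combine Theorem~\ref{thm:shorter} with \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ideals}]
  Since $\chi$ is base point free, the ideal $\mathfrak{a}=R_+S$ satisfies $V(\mathfrak{a})\subset V(B)$. In particular it has height at least $2$. Therefore $H^0_{\mathfrak{a}}(I)=0$ and
  \[H^1_{\mathfrak{a}}(I)\cong H^0_{\mathfrak{a}}(S/I)\subset H^0_B(S/I)=0.\]
  Each $I_{[e]}$ is a direct summand of $I$ as an $R$-module. So every twist of $I$ satisfies the hypothesis of Proposition~\ref{prop:depth} with $q=2$.

  For (1), take $\chi$ ample. We obtain a free complex $F_\bullet$ of length at most $n-1$ and a map $F_\bullet\to\Phi(I)\to I$, which is a quasi-isomorphism away from $V(B)$ by Lemma~\ref{lem:virtual}. Then
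  \begin{equation}
    \label{eq:cyclic}
    S\leftarrow F_0\leftarrow\cdots\leftarrow F_{n-1}\leftarrow0
  \end{equation}
  is the required virtual resolution of $S/I$. The image $J$ of $F_0$ satisfies $J:B^\infty=I$. For (2) there are two cases.\\

  \noindent\emph{Case 1:} $X$ is a surface.

  We show that \eqref{eq:cyclic} is a resolution of $S/J$. Its homology at $F_1$ is a $B$-torsion submodule of a free module, so it is zero. Hence $\coker(F_1\to F_0)$ has projective dimension at most $1$, and its associated primes have height at most $1$. The homology at $F_0$ is a submodule of this cokernel supported in codimension at least $2$, so it is zero too.\\

  \noindent\emph{Case 2:} $X$ is a product of projective spaces, or is smooth of Picard rank $2$.

  In the second situation $X$ is the projectivization of a sum of line bundles on a projective space \cite{Kleinschmidt}. So in both situations the variables fall into groups $\mathbf{y}_0,\ldots,\mathbf{y}_s$ with $B=\bigcap_j\langle\mathbf{y}_j\rangle$ and the following properties. The variables in $\mathbf{y}_0$ have a common base point free degree, which we take as $\chi$. We have $\Cl(X)/\bbZ\chi\cong\bbZ^s$, and for $j\geq1$ the variables in $\mathbf{y}_j$ map to the $j$-th basis vector.

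  Write $|m|_j$ for the sum of the coordinates of $m$ in the $j$-th group. Then $\Lambda_{\bbR}$ is defined by $|m|_1=\cdots=|m|_s=0$. Suppose $|g|_j\leq0$ for all $j\geq1$. Then the box $\Delta_{g,h}$ is nonempty exactly when $h\geq g$ and $|h|_j\geq0$ for all $j\geq1$. So $\tau(x^gS)$ is the ordinary truncation $(x^gS)_{\geq0}$ with respect to the $\bbZ^s$-grading.

  Let $G_\bullet$ be a finite free resolution of $I$. Choose $d\in\Cl(X)$ whose image $(d_1,\ldots,d_s)$ lies in $\bbN^s$ and is at least the $\bbZ^s$-degree of every generator of every $G_i$. Then $\Phi(I(d))$ is quasi-isomorphic to $\tau(G_\bullet(d))=G_\bullet(d)_{\geq0}$. Ordinary truncation is exact, so this complex resolves $J(d)$, where now
  \[J=I\cap\langle\mathbf{y}_1\rangle^{d_1}\cap\cdots\cap\langle\mathbf{y}_s\rangle^{d_s}.\]
  Proposition~\ref{prop:depth} gives $\pdim J\leq n-1$, and so $\pdim S/J\leq n$. Since $I/J$ is $B$-torsion, $J:B^\infty=I$.
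\end{proof}

\begin{remark}
  Larger values of $q$ give shorter resolutions. Let $\chi$ be ample and $1\leq s\leq n$. Suppose that $X$ is smooth, that $\widetilde{M}$ has no closed associated point, and that $H^j(X,\widetilde{M}(\theta+t\chi))=0$ for $0<j<s$, $\theta\in\Theta$, and $t\in\bbZ$. The proof of Theorem~\ref{thm:shorter} then applies with $q=s+1$, and gives $\pdim M'\leq n-s$. For $X=\bbP^n$ and $s=n$ this is the splitting criterion of Horrocks.
\end{remark}

\begin{remark}
  In contrast with Theorem~\ref{thm:main}, the module $M'$ of Theorem~\ref{thm:shorter} cannot always be a submodule of $M$. Let $M$ be the coordinate ring of two skew lines in $\bbP^3$. A module with the same sheaf and projective dimension at most $2$ has depth at least $2$, so it is the full module of twisted sections. That module has dimension $2$ in degree $0$, so it does not embed in $M$.
\end{remark}

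\begin{example}
  Let $X=\bbP^1\times\bbP^1$, with Cox ring $\field[x_1,x_2,y_1,y_2]$. Let $M$ be the kernel of the map $S(-1,0)^2\oplus S(0,-1)^2\to S$ that sends the basis $e_1,e_2,f_1,f_2$ to $x_1,x_2,y_1,y_2$. The Koszul complex shows that $\pdim M=2$, but $\widetilde{M}$ is a vector bundle, so Theorem~\ref{thm:shorter} promises a virtual resolution of length at most $1$.

  Let $M'$ be generated by the four elements $r_{ij}=x_if_j-y_je_i$ of degree $(1,1)$. We have
  \[y_j(x_1e_2-x_2e_1)=x_2r_{1j}-x_1r_{2j},\]
  and there is a symmetric identity for $y_1f_2-y_2f_1$. Thus $M/M'$ is $B$-torsion. The relations among the $r_{ij}$ are generated by
  \[x_2y_2r_{11}-x_2y_1r_{12}-x_1y_2r_{21}+x_1y_1r_{22}=0,\]
  since $M'$ has rank $3$ and these coefficients have no common factor. This gives the resolution
  \[0\to S(-2,-2)\to S(-1,-1)^4\to M'\to0.\]
\end{example}

\end{document}
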